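\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\mathcal P}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\tC}{\widetilde C}
\newcommand{\tX}{\widetilde X}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\ }
\newcommand{\QED}{\begin{flushright}QED\end{flushright}}
\begin{document}

\centerline{\Large\bf The Cubic Surfaces of the Prym Map}

\bigskip\bigskip

\begin{tabbing}
xxxx\=\kill
Introduction\\
\S1. Pryms of dimension 5\\
\>\S1.1 The proper Prym map\\
\>\S1.2 The lattice\\
\>\S1.3 Vanishing thetanulls\\
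\S2. Fibers of $\bar\p:\bar\R_6\to\A_5$\\
\>\S2.1 The structure\\
\>\S2.2 Vanishing cycles\\
\>\S2.3 Proof of the structure theorem\\
\>\S2.4 Special fibers\\
\S3. Cubic surfaces in $|2\Theta|$\\
\>\S3.1 The general fiber\\
\>\S3.2 Roots and cross ratios\\
\>\S3.3 Second order theta functions\\
\>\S3.4 Proofs\\
\S4. Global families
\end{tabbing}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}

The Prym map
$$\p:\R_6\to\A_5$$
takes a connected \'etale double cover of a curve of genus 6 to a principally polarized abelian fivefold $(A,\Theta)$. Its degree is 27 [DS]. Donagi proved [D2, Theorem 4.2] that its monodromy group is $WE_6$, and that the tetragonal construction joins the points of a general fiber in the same pattern as incidence joins the lines of a smooth cubic surface. This theorem concerns only the general fiber, and it produces a graph rather than a surface. The problem of finding the cubic surface at the generic point of $\A_5$ is left open in [D2, \S4.2]. In this paper we replace ``general'' by an explicit and optimal condition, and we find the surfaces.

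Our first result concerns Beauville's proper extension $\bar\p$ of $\p$. Suppose that $\Theta$ has isolated singularities and that $A$ is not the intermediate Jacobian of a cubic threefold. Then over a neighborhood of $A$, the map $\bar\p$ is isomorphic to the scheme of lines of a family of normal cubic surfaces (Theorem 2.1). The singularities of the cubic surface are read off from those of $\Theta$. For every other $A$ the conclusion is false (Theorem 2.2). It follows that a fiber is finite if and only if $\Theta$ has only simple singularities, and that \emph{every} finite fiber, with its scheme structure, is the scheme of lines on a cubic surface. Cones over plane cubics also occur (2.6).

The second result answers Donagi's question. Each of the 27 covers of a general $A$ determines a surface $\Sigma\subset A$, the set of differences of points of its Abel--Prym curve. We show that there is a cubic surface in $|2\Theta|$ whose 27 lines are pencils of divisors through the 27 surfaces $\Sigma$ (Theorem 3.1). It is far from unique: every marked smooth cubic surface occurs, each exactly once. A surface can be chosen rationally in $A$ (Corollary 3.2). One would like a single family of cubic surfaces which is smooth wherever the Prym map is \'etale. We prove that there is none: any family must degenerate along a second divisor (Theorem 4.1). So Theorem 2.1 cannot be made global. We construct the embedding in $|2\Theta|$ only for general $A$.

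The earlier results closest to these are the following. Donagi [D2, Theorem 4.4] describes the fibers over general points of the branch locus and, after a blowup, of the loci of Jacobians and cubic threefolds. The ramification of $\p$ is analyzed by Farkas, Grushevsky, Salvati Manni and Verra [FGSV]. The monodromy over another divisor is computed in [LNRS], and the double-sixes are interpreted in [V]. In dimension 4, Izadi [I], following Clemens, realized Donagi's cubic threefold in $|2\Theta|$, and obtained cubic surfaces over the boundary of $\A_5$ as its hyperplane sections. Her theorem is the model for Theorem 3.1, and the idea of restricting theta functions to $\Sigma$ comes from [I] and [IP].

The main tool in \S2 is the $E_6$ lattice in $H^4(\Theta)$. It was found by Conder, Dewey and Izadi [CDI], after work of Kr\"amer [K] in dimension 4. We use it to turn the vanishing cycles of $\Theta$ into those of a cubic surface. The resulting scheme of lines is then identified with $\bar\R_6$, because the canonical class of $\bar\R_6$ is positive on the fibers. In \S3 the tetragonal construction glues the quadrics through the 27 canonical curves. This identifies a canonical 15-dimensional space of theta functions with the dual of the span of the logarithms of the Cayley--Naruki cross ratios of a cubic surface [N], [HKT].

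\section*{Notation}

We work over $\CC$, and moduli spaces are stacks. Theta divisors are symmetric.

\noindent{\bf Moduli spaces}

\begin{tabbing}
xxxxxxxxx\=\kill
$\bar\R_6$:\> Beauville's allowable double covers.\\
$N_k$:\> the locus in $\A_5$ where $\dim{\rm Sing}\,\Theta\ge k$.\\
$N_0'$:\> the component of the divisor $N_0$ other than $\theta_{\rm null}$.\\
$\cJ$:\> the closure in $\A_5$ of the locus of Jacobians.\\
$\cC$:\> the intermediate Jacobians of smooth cubic threefolds.\\
$\A^\circ$:\> the open set where $\Theta$ has at worst isolated points of multiplicity 2.\\
$Z_B$:\> $\bar\R_6\times_{\A_5}B$, for a ball $B$ in Siegel space.\\
$F(S)$:\> the scheme of lines on a cubic surface $S$; likewise $F(\cS/B)$ for a family.
\end{tabbing}
By [CM, Theorem 1], $\A^\circ=\A_5\setminus(N_1\cup\cC)$.

\noindent{\bf Maps}

A cover is written $\pi:\tC\to C$, with involution $\iota$. When it is \'etale, $\eta$ is its semiperiod and $\psi(p)=\cO_{\tC}(p-\iota p)$ is the Abel--Prym map. The fiber $\bar\p^{-1}(A)$ is the fiber of $Z_B\to B$. It parametrizes covers together with an isomorphism of their Prym with $A$.

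\section{Pryms of dimension 5}

\subsection{The proper Prym map}

We begin with three groups of known facts.

\head{(1.1) Allowable covers} ([B, \S\S3--6], [DS, I.1]). The map $\bar\p$ is proper. Products and Jacobians lie in $N_1$. Hence, by [B, 4.11 and 5.4], a cover whose Prym $A$ is not in $N_1$ has the following form. The fixed points of $\iota$ are exactly the nodes of $\tC$, and the branches there are not exchanged. Every proper subcurve of $C$ meets its complement in an even number of points, which is at least 4.

For such covers, and in families, $A$ is identified with the set of line bundles $M$ on $\tC$ with norm $\omega_C$ and $h^0(M)$ even. Inversion becomes $\iota^*$. Let $s_1,\dots,s_n$ be a basis of $H^0(M)$. Near $M$, the divisor $2\Theta$ is defined by the determinant of an $n\times n$ matrix which vanishes at $M$ and has linear part
$$(s_i\,\iota^*s_j-s_j\,\iota^*s_i),$$
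with entries in $H^0(\omega_{\tC})^-=T^*_0A$.

\head{(1.2) Singular theta divisors} ([Deb2], [GSM]; see [FGSV, \S\S1--2]). At a general point of $N_0'$, the divisor $\Theta$ has exactly two singular points $\pm a$, and they are ordinary double points. For $A\in\A^\circ$, every singular point of $\Theta$ is a limit of such points, unless it is an ordinary double point with $a=-a$.

\head{(1.3) Ramification} ([FGSV, Theorems 0.4 and 0.8]). The ramification divisor $\cQ\subset\R_6$ is irreducible and dominates $N_0'$. It consists of the covers for which some $M$ as in (1.1) has $h^0(M)\ge4$. We have $\p^*N_0'=2\cQ+\cU$, where $\cU$ is the pullback of the Gieseker--Petri divisor of $\M_6$, along which two of the five $g^1_4$'s coincide. The singular covers of (1.1) lie in an irreducible divisor $\Delta^{\rm ram}$, whose image in $\A_5$ is a divisor.

\head{Lemma 1.4} {\it Let $B$ be a ball lying over $\A^\circ$.
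\begin{enumerate}
\item[(1)] $Z_B$ is smooth of dimension 15. Its stabilizers are trivial outside a subset of codimension $\ge3$.
\item[(2)] No divisor of $Z_B$ maps to a subset of codimension $\ge2$ in $B$.
\item[(3)] The canonical class of $Z_B$ has positive degree on every complete curve.
\end{enumerate}}

\noindent{\bf Proof.} The deformations of $(\tC,\iota)$ are unobstructed. A node $uv=t$ of $\tC$ lies over a node $xy=t^2$ of $C$, so $Z_B\to\bar\M_6$ is locally finite, and is simply ramified along $\Delta^{\rm ram}$. Outside codimension 3, the curve $C$ has at most two nodes, so it is irreducible by (1.1). Among these curves, those with an automorphism have codimension $\ge4$ in $\bar\M_6$. For the others, ${\rm Aut}(\tC,\iota)=\{1,\iota\}$, and $\iota$ acts on $A$ as $-1$. This proves (1).

A contracted divisor is either a boundary divisor or a ramification divisor. Both are excluded by (1.3), which proves (2).

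Let $\lambda,\kappa$ be the classes pulled back from $\bar\M_6$, let $\tilde\lambda$ be the Hodge class of $\tC$, and put $\delta=[\Delta^{\rm ram}]$. The boundaries of $\bar\M_6$ and $\bar\M_{11}$ pull back to $2\delta$ and $\delta$. The standard formulas [HM] give
$$K=13\lambda-3\delta,\qquad 12\lambda=\kappa+2\delta,\qquad 12\tilde\lambda=2\kappa+\delta .$$
A complete curve lies in a fiber, so $\tilde\lambda-\lambda$ has degree 0 on it. In degrees, therefore, $\delta=\kappa=4\lambda$ and $K=\kappa/4$. This is positive because $\kappa$ is ample on $\bar\M_6$.
\QED

\subsection{The lattice}

\noindent{\bf Theorem 1.5} [D2, 4.2 and 4.4] {\it For general $A$, the tetragonal relation on $\p^{-1}(A)$ is isomorphic to the incidence relation of the 27 lines, and the monodromy group is $WE_6$. Over $N_0'$ the structure is that of the lines on a one-nodal cubic surface, with monodromy group $S_6$.}

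We therefore denote the points of a general fiber by $\ell,m,\dots$, and call the 45 tetragonal triples \emph{triangles}. The five triangles through $\ell$ correspond to the five $g^1_4$'s on its base curve.

For smooth $\Theta$, let $\mathbb K^+$ be the $(-1)$-invariant part of the kernel of $H_4(\Theta,\QQ)\to H_4(A,\QQ)$. Each cover $\ell$ determines a class $\gamma_\ell\in H_4(\Theta)$, that of a translate of its Prym--Brill--Noether surface.

\head{Theorem 1.6} [CDI, Theorems 1 and 2.1] {\it For general $A$, the classes $\gamma_\ell-\gamma_m$ span $\mathbb K^+$. Let $\Lambda$ be the lattice they generate, with $-\frac12$ times the intersection form. If the fiber is matched with the lines of a smooth cubic surface $S$ as in Theorem 1.5, then $\gamma_\ell-\gamma_m\mapsto \ell-m$ is an isometry of $\Lambda$ onto $K_S^\perp\subset{\rm Pic}(S)$.}

So over a dense Zariski open set we have a local system $\Lambda$ of negative definite $E_6$ lattices, with monodromy in $WE_6$. The 54 shortest vectors of $\Lambda^*$ form two opposite orbits, and either one is identified with the fiber of $\p$.

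\subsection{Vanishing thetanulls}

\noindent{\bf Proposition 1.7} {\it If $A\in\A^\circ$ and $a=-a$ is a singular point of $\Theta$, then the tangent cone at $a$ is a quadric of rank $\ge4$.}

\noindent{\bf Proof.} Suppose not. The vanishing of a theta constant, with Hessian of rank $\le3$, imposes at most $1+3$ conditions. So it holds on an irreducible locus $T$ of dimension $\ge11$ over $\A^\circ$.

By (1.3), the two singular points at a general point of $N_0'$ have $h^0\ge4$ for a suitable cover. By (1.2), properness and semicontinuity, each point of $T$ is then the Prym of a cover for which the bundle $M$ corresponding to $a$ has $h^0(M)\ge4$. Take a general member of an irreducible family of such covers which dominates $T$. The curve $C$ varies with at least 11 moduli, so it has $n\le4$ nodes.

If $C$ is reducible, then by (1.1) it is a general union of two smooth curves meeting at 4 points, of genera $(1,2)$ or $(0,3)$. In the first case $A$ is isogenous to the product of a surface and a threefold. It then has at most 9 moduli, which is impossible. In the second case let $X$ be the component of genus 3. If $C$ is irreducible, let $X$ be its normalization. Let $\tX\to X$ be the induced cover, which is connected. Then $H^0(M)$ injects into $H^0(\tX,M)$: in the reducible case, $M$ has degree 2 on the other component, which meets $\tX$ at 4 points.

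Since $a$ has multiplicity 2, (1.1) shows that $h^0(M)=4$ and that the tangent cone is the Pfaffian of the matrix displayed there. As $\iota^*M\cong M$, we can split $H^0(M)=H^+\oplus H^-$ into eigenspaces. Both are isotropic for this matrix and the Pfaffian is non-zero, so both have dimension 2. The Pfaffian is then the determinant of the multiplication map
$$H^+\otimes H^-\to H^0(\omega_{\tC})^- .$$
It has rank $\le3$, so this map has a kernel. Since $\tX$ is irreducible, the kernel contains no tensor of rank one. Hence $s_1t_2=s_2t_1$ for suitable bases $s_i$ of $H^+$ and $t_i$ of $H^-$. On $\tX$ put
$$\varphi=s_1/s_2=t_1/t_2,\qquad h=s_1/t_1=s_2/t_2 .$$
The function $\varphi$ is invariant and $h$ is anti-invariant. Let $d,e\ge1$ be the degrees of $\varphi$ and $h^2$ on $X$. The four sections define the map $(\varphi h:h:\varphi:1)$, which has degree $2d+e$ on $\tX$.

In the reducible case this gives $2d+e\le8$. But $d,e\ge3$ on a general curve of genus 3. So $C$ is irreducible. Let $k$ be the number of nodes at whose two branches $\varphi$ takes different values. All four sections vanish at such a node, so
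$$2d+e+2k\le10 .$$

If $e\ge3$ then $d+k\le3$, and $C$ is a limit of smooth trigonal curves [HM, \S4]. The cover deforms with $C$, so $A\in\cJ$ by Recillas' theorem [R]. This contradicts $A\in\A^\circ$.

If $e\le2$ then $X$ is hyperelliptic of genus $6-n$. The $2n$ branch points of $\tX\to X$ are the zeros and poles of odd order of $h^2$, so they form $n$ fibers of the $g^1_2$. Thus $C$ has at most $(11-2n)+n$ moduli, which forces $n=0$. Then $C$ is hyperelliptic, and again $A\in\cJ$.
\QED

\section{Fibers of $\bar\p:\bar\R_6\to\A_5$}

\subsection{The structure}

We give the same name to hypersurface singularities which differ by a sum of squares. The simple ones are $A_k,D_k,E_6,E_7,E_8$, and $\widetilde E_6$ is the cone over a smooth plane cubic. A normal cubic surface either has simple singularities and finitely many lines, or is such a cone, whose lines are its rulings [BW].

\head{Theorem 2.1} {\it Let $A\in\A_5\setminus(N_1\cup\cC)$, and let $B$ be a small ball about a period matrix $\tau_0$ of $A$. There are a family $\cS\subset B\times\PP^3$ of normal cubic surfaces and an isomorphism over $B$,
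$$Z_B\cong F(\cS/B),$$
which over a general point of $B$ takes the tetragonal relation to incidence. In particular $\bar\p^{-1}(A)\cong F(S)$ as schemes, where $S$ is the fiber at $\tau_0$. The singular points of $S$ are obtained as follows.
\begin{enumerate}
\item[(1)] A pair of singular points $a\ne-a$ of $\Theta$ is simple or of type $\widetilde E_6$. It gives one point of the same type on $S$.
\item[(2)] A singular point $a=-a$ of $\Theta$ has type $A_{2k-1}$. It gives one point of type $A_{k-1}$ on $S$ (none if $k=1$).
\end{enumerate}}

\head{Theorem 2.2} {\it If $A\in N_1\cup\cC$, then $\bar\p^{-1}(A)$ is infinite, and there is no neighborhood of $A$ over which $\bar\p$ is the scheme of lines of a family of normal cubic surfaces. Consequently, for every $A\in\A_5$ the following are equivalent:
\begin{enumerate}
\item[(1)] $\bar\p^{-1}(A)$ is finite.
\item[(2)] $\Theta$ has at worst simple singularities.
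\item[(3)] $\bar\p^{-1}(A)$ is the scheme of lines on a cubic surface with at worst simple singularities.
\end{enumerate}}

We construct $\cS$ in \S2.2 and prove Theorem 2.1 in \S2.3. Theorem 2.2 is proved in (2.7).

\subsection{Vanishing cycles}

Fix $A\in\A^\circ$. We shrink $B$ as needed. Let $B^*\subset B\setminus N_0$ be the complement of a proper analytic subset, over which $Z_B$ is \'etale and the local system $\Lambda$ is defined.

\head{Lemma 2.3} {\it The singular points of $\Theta$ have the types listed in Theorem 2.1. For each $a\in{\rm Sing}\,\Theta/\pm1$ there is a function $g_a(x,y,z;\tau)$, defined near $(0;\tau_0)$, with the following properties.
\begin{enumerate}
\item[(1)] At $\tau_0$, the surface $g_a=0$ has the type prescribed for $S$. Moreover $d_\tau g_a\neq0$.
\item[(2)] For $\tau\notin N_0'$ these surfaces are all smooth. At a general point of any component of $N_0'\cap B$ they have altogether one singular point, a node.
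\item[(3)] Let $\Lambda_a$ be the local system on $B^*$ of Milnor lattices of $g_a$. There is a map $j:\bigoplus\Lambda_a\to\Lambda$ of local systems which preserves the forms. The monodromy is trivial on the orthogonal complement of its image.
\end{enumerate}}

\noindent{\bf Proof.} A cycle in a Milnor fiber of $\Theta$ bounds in the abelian variety. So the invariant part of the homology of the Milnor fibers maps to $\mathbb K^+$, where the intersection form is positive definite of rank 6.

Let $a\ne-a$. The map $x\mapsto x+(-1)_*x$ from the Milnor lattice at $a$ to $\mathbb K^+$ doubles the form. So this lattice is semidefinite, of rank $\le6$ modulo its radical. By Arnold's classification [A], [AGV], an isolated hypersurface singularity with semidefinite lattice is simple or one of $\widetilde E_6,\widetilde E_7,\widetilde E_8$. The last two have rank 7 and 8 modulo the radical. In the remaining cases the corank is at most 3, and the splitting lemma with parameters puts the theta function in the form
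$$\theta=g_a(x,y,z;\tau)+v^2+w^2 .$$
Adding two squares preserves the Milnor lattice and its monodromy, and changes the sign of the form. So we get a map $\Lambda_a\to\Lambda_\QQ$ which preserves the forms.

Let $a=-a$. Then $\theta$ can be taken to be even about $a$. By Proposition 1.7 and the equivariant splitting lemma,
$$\theta=u(x^2;\tau)+y_1^2+y_2^2+y_3^2+y_4^2,$$
where $u(\,\cdot\,;\tau_0)$ has a zero of some order $k\geq1$. Put $g_a=u(x;\tau)+y^2+z^2$. The Milnor lattice of $\theta$ consists of the cycles of degree 0 on the $2k$ roots of $u(x^2;\tau)$. The antipodal map of $S^3$ has degree 1, so $-1$ acts on it through $x\mapsto-x$. The invariant part is thus the lattice of cycles of degree 0 on the $k$ roots of $u$, with twice the standard form. Again we get a map $\Lambda_a\to\Lambda_\QQ$ which preserves the forms.

Let $j$ be the sum of these maps. The Hessian of $\theta$ at $a$ is non-zero, so the heat equation gives $d_\tau g_a\ne0$. This proves (1), and (2) follows from (1.2). The monodromy changes a class by cycles supported in the Milnor fibers, so it fixes the orthogonal complement of the image of $j$.

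It remains to show that $j$ takes values in $\Lambda$. Choose coordinates $\tau=(t,\tau')$ with $\partial g_a/\partial t\ne0$, and solve $g_a=0$ as $t=f_{\tau'}(x,y,z)$. By (2), the function $f_{\tau'}$ is a morsification for general $\tau'$. So $\Lambda_a$ is generated by cycles $\epsilon$ which vanish at general points of $N_0'\cap B$. The local monodromy at such a point acts on $\Lambda_\QQ$ as the reflection in $j(\epsilon)$. Every reflection in $WE_6$ is the reflection in a root, and $j(\epsilon)^2=-2$. Hence $j(\epsilon)$ is a root of $\Lambda$.
\QED

\head{Lemma 2.4} {\it There is a family $\cS\to B$ of normal cubic surfaces $S_\tau$ such that:
\begin{enumerate}
\item[(1)] $S_{\tau_0}$ has the singularities prescribed in Theorem 2.1.
\item[(2)] $S_\tau$ is smooth for $\tau\notin N_0'$. At a general point of any component of $N_0'\cap B$ it has a single node, at which $\cS$ is smooth.
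\item[(3)] Over $B^*$ there is an isomorphism $Z_B\cong F(\cS/B)$ taking the tetragonal relation to incidence.
\end{enumerate}}

\noindent{\bf Proof.} For (3) it suffices to find an isometry of local systems $\Lambda\cong K^\perp_{S_\tau}$. After a change of sign, it will match the two sets of 27 shortest dual vectors and their inner products.

Suppose first that all the singularities are simple. Then $j$ is injective, and its image $\Lambda'$ is generated by roots. Every such sublattice of $E_6$ is the lattice of $(-2)$-curves on the minimal resolution of some cubic surface $S$ ([BW], [Dol, \S9.2]). The space of cubics near $S$ maps submersively to the product of the miniversal deformation spaces of its singular points [dPW]. By [Br], this product is the germ of $\Lambda'_\CC/W(\Lambda')$ at 0, with the tautological monodromy. A section of the submersion gives a family of cubic surfaces over this germ, whose monodromy on $K^\perp$ is the action of $W(\Lambda')$ on $\Lambda$.

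Through $j$, the same germ is the product of the miniversal deformation spaces of the surfaces $g_a=0$. So the functions $g_a$ define a map $B\to\Lambda'_\CC/W(\Lambda')$. Let $\cS$ be the pullback of our family. All three assertions follow from Lemma 2.3.

Suppose now that some $a$ has type $\widetilde E_6$. Then $\Lambda_a$ modulo its radical is an $E_6$ lattice, so $j$ maps it isomorphically onto $\Lambda$. The other $\Lambda_b$ are zero, since they are generated by cycles which map to roots orthogonal to $\Lambda$. The miniversal deformation of $\widetilde E_6$ is a family of affine cubic surfaces with smooth curve at infinity. Let $\cS$ be the pullback to $B$ of their projective closures. The inclusion of the Milnor fiber induces an isometry of $\Lambda_a$ modulo its radical onto $K_{S_\tau}^\perp$. The assertions follow as before.
\QED

\subsection{Proof of the structure theorem}

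\noindent{\bf (2.5) Proof of Theorem 2.1.} Put $F=F(\cS/B)$. We must extend the isomorphism of Lemma 2.4(3) over all of $B$.

The scheme $F$ is the zero locus of a section of a bundle of rank 4 on $B\times{\rm Gr}(2,4)$. So its components have dimension $\ge15$. Its fibers over $B$ are finite except at cones, where they are curves, and cones occur in codimension $\ge2$. Hence $F$ is a local complete intersection of dimension 15, and all its components dominate $B$.

Moreover, $F$ is smooth over the complement of a subset of codimension 2 in $B$. Indeed, for a line $l$ on a one-nodal cubic, the derivatives in the Grassmannian directions span all of $H^0(\cO_l(3))$ if $l$ misses the node. Otherwise they span the sections which vanish at the node. The missing section is supplied by a derivative in $\tau$, by Lemma 2.4(2).

The spaces $Z_B$ and $F$ are proper over $B$ and agree over $B^*$. So they have the same normalized Stein factorization, and we obtain a bimeromorphic map $f:Z_B\dashrightarrow F$. Now $Z_B$ is smooth, and $F$ contains no rational curves. Resolving $f$ by blowups with smooth centers, we see that $f$ is already a morphism. It is proper, hence surjective.

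By Lemma 1.4(2) and the surjectivity of $f$, no divisor of $F$ maps to a subset of codimension $\ge2$ in $B$. So $F$ is smooth in codimension 1. It is therefore normal and Gorenstein. By Lemma 1.4(1) and (2), $f$ is an isomorphism in codimension 1, so
$$K_{Z_B}=f^*K_F .$$
By Lemma 1.4(3), $f$ contracts no curve. Thus $F$ is the coarse space of $Z_B$.

Locally, then, $F=T/G$, where $T$ is smooth and the stabilizer $G$ acts freely outside codimension 3. The purity theorem for complete intersections [SGA2, X.3.4] shows that $T\to F$ is \'etale. So $G$ is trivial and $f$ is an isomorphism.
\QED

\subsection{Special fibers}

\noindent{\bf (2.6) Cones.} The case $\widetilde E_6$ does occur. Start with a smooth cubic threefold $x^2l(y)+c(y)=0$, where $y\in\CC^4$ and $l,c$ have degrees 1 and 3. Its intermediate Jacobian is a quotient of $E\times A'$, where $E$ is elliptic and the polarizations have types $(2)$ and $(1,1,1,2)$ [CMZ]. Near the triple point, the theta divisor has an equation
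$$t_1(y)+\phi(x)\,t_2(y)=0,$$
where $\phi$ has degree 2 on $E$ and $\phi(0)=0$. Its tangent cone is the cubic. So $\phi$ has a double zero, and $t_1,t_2$ have leading terms $c,l$.

Now vary $E$ slightly, keeping $A'$ and the $t_i$ fixed. The branch points of $\phi$ form an orbit of a fixed Klein four-group, so they move away from 0. The double zero splits into two simple zeros. At each of them the equation begins with $x\,l(y)+c(y)$, which has type $\widetilde E_6$. The new abelian variety has isolated singularities and is not in $\cC$. By Theorem 2.1, its Prym fiber is the scheme of lines on the cone over the plane cubic $l=c=0$. Compare the one-dimensional fibers of a ramified Prym map found in [CMZ].

\head{(2.7) The excluded loci. Proof of Theorem 2.2.} The existence of a family as in Theorem 2.1 is an open condition, and infinite fibers stay infinite under specialization. So it suffices to show that, at a general point of each component of $N_1\cup\cC$, the fiber is neither finite nor an irreducible curve.

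By [Deb1] and [D1], the components of $N_1$ are $\cJ$, $\A_1\times\A_4$, and three loci of Pryms of bielliptic curves, of dimensions $10,9,9$. Over $\cC$, $\cJ$ and $\A_1\times\A_4$, the fibers have dimension $\ge2$. They contain, respectively, the plane quintics given by the lines of the threefold [DS, V], the Wirtinger covers, and the covers of genus 5 with an elliptic tail attached.

By [D2, 3.7 and 3.8], the three bielliptic loci are also the images of three families of singular covers. Their base curves are:
\begin{itemize}
\item hyperelliptic curves of genus 4 with two pairs of points identified;
\item unions of a rational curve and a hyperelliptic curve of genus 3, meeting at 4 points;
\item unions of curves of genera 1 and 2, meeting at 4 points.
\end{itemize}
These families have dimensions $11,10,11$. So the general fiber contains a complete curve of singular covers, and also a smooth cover. This proves the first assertion. The equivalences now follow from Theorem 2.1.
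\QED

\noindent{\bf Remark 2.8} Each component of the locus of vanishing thetanulls of rank $\le3$ has dimension $\ge11$. By Proposition 1.7 and the list above, it lies in $\cJ$ or in $\A_1\times\A_4$. So an indecomposable fivefold with such a thetanull is a Jacobian. Agostini and Chua [AC] proved this up to extra components.

\section{Cubic surfaces in $|2\Theta|$}

\subsection{The general fiber}

In this section $A$ is general, so each of its 27 covers $\tC_\ell\to C_\ell$ is general in $\R_6$. Let $\Gamma_{00}\subset H^0(A,2\Theta)$ be the 16-dimensional space of sections of multiplicity $\ge4$ at 0. Put
$$\Sigma_\ell=\{\psi(p)-\psi(q)\ |\ p,q\in\tC_\ell\}\subset A,$$
and let $\Gamma_\ell\subset\Gamma_{00}$ be the space of sections which vanish on $\Sigma_\ell$. A \emph{marking} of a smooth cubic surface is a bijection of its lines with $\p^{-1}(A)$ which takes incidence to the tetragonal relation.

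\head{Theorem 3.1} {\it Let $A\in\A_5$ be general, and let $S\subset\PP^3$ be any marked smooth cubic surface. There is a unique linear embedding
$$\varepsilon:\PP^3\hookrightarrow\PP\Gamma_{00}\subset|2\Theta|$$
such that, for each $\ell\in\p^{-1}(A)$, the line of $S$ marked by $\ell$ is
$$\{x\in\PP^3\ |\ \mbox{the divisor }\varepsilon(x)\mbox{ contains }\Sigma_\ell\}.$$}

\noindent{\bf Corollary 3.2} {\it There is a smooth cubic surface in $\PP\Gamma_{00}$, defined over the function field of $\A_5$, whose lines correspond in this way to the generic fiber of $\p$.}

In \S3.2 we construct a vector space $G_0$, with 27 subspaces, in which the analogous statement holds. In \S\S3.3 and 3.4 we identify it with a hyperplane in $\Gamma_{00}$.

\subsection{Roots and cross ratios}

The letters $a,b,c,d,e$ now denote distinct indices in $\{1,\dots,5\}$. Let $V$ be the 5-dimensional space with generators $q_{ab}=q_{ba}$ and relations $\sum_bq_{ab}=0$. For fixed $a$, the four $q_{ab}$ span a 3-dimensional subspace $J_a$. In the plane $V/J_a$ we have $q_{bc}=q_{de}$, and the three vectors so obtained are pairwise independent with sum zero. It follows that
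$$J_a+J_b=V,\qquad J_a\cap J_b=\CC q_{ab},\qquad J_a\cap J_b\cap J_c=0 .$$

Fix a line $\ell$, and number the five triangles through it. The roots orthogonal to $\ell$ form the system $D_5=\{\pm e_a\pm e_b\}$. The two other lines $m_a^\pm$ of the $a$-th triangle project to $\pm e_a$. The 16 lines skew to $\ell$ are indexed by the sign vectors $\sigma=(\sigma_1,\dots,\sigma_5)$ of a fixed parity. We number the triangles through $\sigma$ so that the $a$-th contains one of $m_a^\pm$. Its third line $\sigma^a$ is obtained from $\sigma$ by changing every sign but the $a$-th.

Let $V^\ell$ be the copy of $V$ indexed by the triangles through $\ell$. For a root $\alpha$, put $q^\ell_\alpha=q_{ab}$ if $\alpha=\pm e_a\pm e_b$, and $q_\alpha^\ell=0$ if $\alpha$ is not orthogonal to $\ell$.

The roots orthogonal to a triangle $t$ form a $D_4$, which is the union of three systems $4A_1$. Let $V^t$ be the plane generated by three vectors with sum zero, indexed by these systems. If $t$ is the $a$-th triangle through $\ell$, we identify $V^\ell/J_a$ with $V^t$ by sending $q_{bc}$ to the system $\{\pm e_b\pm e_c,\pm e_d\pm e_e\}$. Define
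$$G=\Big\{(w_\ell)\in\bigoplus_\ell V^\ell\ \Big|\ w_\ell,w_m\mbox{ have the same image in }V^t\mbox{ whenever }\ell,m\in t\Big\}.$$
It contains the 36 vectors $v_\alpha=v_{-\alpha}=(q^\ell_\alpha)_\ell$. Let $G_0$ be their span.

\head{(3.3)} Suppose that a tuple $(w_m)$ satisfies only the weaker condition that, for each $t$, its three images in $V^t$ are all zero or all non-zero. If it vanishes at $m_a^\pm$ and $m_b^\pm$, then $w_\sigma\in J_a\cap J_b$. So
$$w_\sigma=x_\sigma q_{ab}$$
for some numbers $x_\sigma$. If these are all zero, then $w=0$. Indeed, each $w_{m_c^\pm}$ then lies in four of the five subspaces $J$, so it vanishes, and then $w_\ell$ lies in all five.

\head{Lemma 3.4} {\it
\begin{enumerate}
\item[(1)] An element of $G$ vanishing at $m_a^\pm$ and $m_b^\pm$ is a combination of $v_{e_a+e_b}$ and $v_{e_a-e_b}$.
\item[(2)] For fixed $a$, any linear relation among the eight $v_{e_a\pm e_b}$ has equal coefficients.
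\item[(3)] $\dim G_0\ge15$.
\end{enumerate}}

\noindent{\bf Proof.} The $\sigma$-component of $v_{e_a\pm e_b}$ is $q_{ab}$ if $\sigma_a\sigma_b=\mp1$, and is zero otherwise.

In (1), we have $x_\sigma=x_{\sigma^c}$ for $c\ne a,b$. The three involutions $\sigma\mapsto\sigma^c$ generate a group with two orbits, distinguished by $\sigma_a\sigma_b$. So we can subtract a combination of the two vectors to make all $x_\sigma$ vanish, and apply (3.3).

For (2), evaluate the relation at $\sigma$. The four coefficients which appear must be equal, and the four signs $\sigma_a\sigma_b$ take all 16 values as $\sigma$ varies.

Finally, $G_0$ has dimension $>1$ and is a quotient of the permutation representation of $WE_6$ on the 36 pairs of roots. The irreducible constituents of this representation have dimensions $1,15,20$.
\QED

\head{Proposition 3.5} {\it Let $S\subset\PP(E)$ be a marked smooth cubic surface, with lines $\PP(E_\ell)$. There is an injective linear map $\varepsilon=(\varepsilon_\ell):E\to G_0$ with $\ker\varepsilon_\ell=E_\ell$ for all $\ell$. Every linear map $\varepsilon':E\to G$ with $\varepsilon'_\ell(E_\ell)=0$ for all $\ell$ is a multiple of $\varepsilon$.}

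\noindent{\bf Proof.} Let $f$ be the equation of $S$ and $R$ its Jacobian ring. Duality in $R$ identifies $H^1(T_S)=R_3$ with $R_1^*=E$. The five tritangent planes through $\ell$ define a point $z\in\M_{0,5}$. Let $\varepsilon_\ell$ be the derivative $H^1(T_S)\to T_z\M_{0,5}$, followed by
$$\dot z\longmapsto\sum_{a<b}\frac{\dot z_a-\dot z_b}{z_a-z_b}\,q_{ab}\in V^\ell .$$
The last map records the logarithmic derivatives of the cross ratios, so it is injective.

To find the kernel, write $\ell=\{x_0=x_1=0\}$ and $f=x_0Q_0+x_1Q_1$. Then $S$ is the blowup of the quartic del Pezzo surface
$$S'=\{Q_0=x_1w,\ \ Q_1=-x_0w\}\subset\PP^4$$
at $(0:0:0:0:1)$. The point $z$ is the set of singular quadrics of the pencil, which is the modulus of $S'$. So $H^1(T_S)\to T_z\M_{0,5}$ is onto, and its 2-dimensional kernel comes from moving the center of the blowup. Moving the center in the direction $v\in E_\ell$ changes $f$ by $\dot f=Q_0\,\partial_vQ_1-Q_1\,\partial_vQ_0$. We have
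$$x_0\dot f=f\,\partial_vQ_1-Q_1\,\partial_vf,\qquad x_1\dot f=Q_0\,\partial_vf-f\,\partial_vQ_0 .$$
Both vanish in $R$, so $\ker\varepsilon_\ell=E_\ell$. Since $S$ has skew lines, $\varepsilon$ is injective.

The inclusion $\varepsilon(E)\subset G_0$ is a closed condition, so we may check it for general $S$. We use the classical expression of cross ratios by roots, cf.\ [N], [HKT]. A general $S$ is the blowup of six points $(t_i,t_i^3)$ of a cuspidal cubic. Restriction to that curve gives a homomorphism $h:K_S^\perp\to\CC$, whose values on the roots include $t_i-t_j$ and $t_i+t_j+t_k$. Take for $\ell$ the conic through the first five points. Then the $z_a$ are the slopes of the lines joining them to the sixth. Up to a common additive constant,
$$z_a=(t_a+t_6/2)^2=h(e_a)^2 .$$
By changing the marking we get the formula $z_a=h(e_a)^2$ for every $\ell$. So a variation $\dot h$ is sent by $\varepsilon$ to $\sum_{\alpha>0}(\dot h(\alpha)/h(\alpha))\,v_\alpha\in G_0$. For general $S$ these variations span $H^1(T_S)$.

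Now consider $\varepsilon'$, and fix $\ell$. A tritangent plane is spanned by its lines. So the composite $E\to V^\ell/J_a$ has the form $l_a\otimes y_a$, where $l_a$ is the equation of the $a$-th plane through $\ell$ and $y_a\in V^\ell/J_a$.

For dimension reasons there is a non-trivial relation $\mu_a+\mu_b+\mu_c=0$ with $\mu_i\in(V^\ell/J_i)^*$. No $\mu_i$ is zero, and $\mu_a$ kills $q_{bc}$. Thus
$$\mu_a(y_a)\,l_a+\mu_b(y_b)\,l_b+\mu_c(y_c)\,l_c=0 .$$
The $l_i$ are pairwise independent, so if one coefficient vanishes then all do. Hence the condition $y_a\in\CC q_{bc}$ depends only on the set $\{a,b,c\}$. It is also equivalent to the condition for $\{a,d,e\}$. These equivalences connect all ten triples. So the single linear condition $y_1\in\CC q_{23}$ forces every $y_a$ to vanish, and then $\varepsilon'_\ell=0$.

It follows that $\varepsilon'_\ell=c_\ell\varepsilon_\ell$ for some scalar $c_\ell$. If $\ell,m\in t$, then $c_\ell=c_m$, because the map $E\to V^t$ induced by $\varepsilon$ is non-zero. So all the $c_\ell$ are equal.
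\QED

\subsection{Second order theta functions}

\noindent{\bf (3.6) The del Pezzo surface.} Fix $\ell$, and write $C=C_\ell$. We denote spaces of quadrics by $I_2$. The canonical curve is a quadric section of a smooth quintic del Pezzo surface $Y\subset\PP^5$ [SB]. The five conic pencils of $Y$ cut out the five $g^1_4$'s $L_a$. The planes of the $a$-th pencil sweep out a Segre threefold $X_a=\PP^1\times\PP^2$, in which $Y$ has bidegree $(1,2)$. The bundle $H_a=\omega_C\otimes L_a^{-1}$ maps $C$ to a plane sextic with four nodes, indexed by $b\ne a$. The two points over the $b$-th node form the divisor of $H_a\otimes L_b^{-1}$.

The pencils $a$ and $b$ define a quadric $q_{ab}$ of rank 4, containing $X_a$ and $X_b$, whose vertex is a line of $Y$. Under $I_2(X_a)\cong H^0(H_a)^*$, the four $q_{ab}$ become the four nodes, so they satisfy a single relation. Using the action of ${\rm Aut}(Y)=S_5$, twisted by a character if necessary, we can scale them so that $\sum_bq_{ab}=0$ and $q_{ba}=\pm q_{ab}$. The minus sign would give an irreducible representation of dimension 6 inside $I_2(Y)$, which has dimension 5. So there is an isomorphism, unique up to a scalar,
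$$I_2(Y)\cong V^\ell,\qquad I_2(X_a)\cong J_a .$$

Since $\p$ is \'etale at $\ell$, the Prym-canonical curve lies on no quadric [D2, 1.6]. Hence $h^0(H_a\otimes\eta)=1$, as two sections together with the pencil $L_a$ would produce one. Equivalently, $h^0(L_a\otimes\eta)=0$.

For $N\in{\rm Pic}^5(C)$, the determinantal locus
$$D_N=\{x\in A\ |\ h^0(\pi^*N\otimes x)>0\}$$
is either all of $A$ or a divisor in $|2\Theta|$ [M]. It is unchanged when $N$ is replaced by $\omega_C\otimes N^{-1}$. If $h^0(N)=2$, let $q_N\in I_2(C)$ be the quadric of rank $\le4$ defined by these two pencils. For the next lemma, compare [I] and [IP].

\head{Lemma 3.7} {\it There is a surjection $r_\ell:\Gamma_{00}\to I_2(C)$ with kernel $\Gamma_\ell$, such that:
\begin{enumerate}
\item[(1)] If $\pi p\ne\pi q$, then $f\in\Gamma_{00}$ vanishes at $\psi(p)-\psi(q)$ if and only if $r_\ell(f)$ contains the chord joining $\pi p$ and $\pi q$.
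\item[(2)] If $h^0(N)=2$ and $h^0(N\otimes\eta)=0$, then $D_N$ is a divisor, its equation $f_N$ lies in $\Gamma_{00}$, and $r_\ell(f_N)$ is a non-zero multiple of $q_N$.
\end{enumerate}}

\noindent{\bf Proof.} Let $\Delta,\Delta'\subset\tC\times\tC$ be the diagonal and the graph of $\iota$, and put $\delta(p,q)=\psi(p)-\psi(q)$. By the see-saw principle,
$$\delta^*\cO(2\Theta)=(\omega_{\tC}\boxtimes\omega_{\tC})(2\Delta-2\Delta').$$

Take $N$ as in (2), and put $M=\pi^*N$ and $D=p+\iota q$. Away from $\Delta\cup\Delta'$, the cohomology of $M(D-\iota D)$ is computed by a map
$$H^0(M)\oplus M(D)|_D\longrightarrow M|_{\iota D}\oplus H^1(M)$$
whose component $H^0(M)\to H^1(M)$ is zero. Its determinant is the product of the evaluation determinants of the two pencils, which is the polar form of $q_N$. The classes of $\Delta$ and $\Delta'$ are independent. So $\delta^*f_N$ equals this polar form up to a scalar, as a meromorphic section of $\omega_{\tC}\boxtimes\omega_{\tC}$. As a section of $\delta^*\cO(2\Theta)$, it then vanishes to order $\ge4$ along $\Delta$. So $f_N(0)=0$, and the Hessian of $f_N$ at 0 vanishes on the Prym-canonical curve, hence is zero. Since $f_N$ is even, it lies in $\Gamma_{00}$.

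Such $N$ exist: take $L_a(p)$ for general $p$. They are therefore dense in the irreducible surface $W^1_5(C)$.

For any $f\in\Gamma_{00}$, the pullback $\delta^*f$ is a section of $\omega_{\tC}\boxtimes\omega_{\tC}$ which vanishes on $\Delta$ and $\Delta'$. Since $f/f_N$ is even, this section is symmetric and is invariant under $(\iota,\iota)$. So it is the sum of a quadric through the canonical curve and a quadric through the Prym-canonical curve. The latter is zero, and we let $r_\ell(f)$ be the former. This gives (1), (2) and the kernel. The $q_N$ span $I_2(C)$ by Green's theorem [G], so $r_\ell$ is onto.
\QED

\head{(3.8) Tetragonal neighbors.} For $m=m_a^\pm$, the curve $\tC_m$ consists of divisors $D$ on $\tC$ which lift members of $|L_a|$. The map $D\mapsto\cO(D)$ is its Abel--Prym map, up to translation [D2, 2.16]. So $\Sigma_m$ consists of the bundles $\cO(D-D')$ with $D,D'\in\tC_m$. We draw two consequences.

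First, $\pi^*L_a\otimes\cO(D-D')=\cO(D+\iota D')$ is effective. So $D_{L_a(p)}$ contains $\Sigma_{m_a^+}$ and $\Sigma_{m_a^-}$, for every $p\in C$.

Second, let $y\in\PP^1$ be a point with reduced fiber in $|L_a|$, and choose lifts $p_1,\dots,p_4$ of the points of this fiber. Consider the points
$$R(y)=\{\pm\psi(p_i)\pm\psi(p_j)\ |\ i\ne j\}\subset A .$$
These are also the differences $D-D'$ of the points of $\tC_m$ over $y$ with $D'\ne D,\iota D$. So $R(y)$ is the same set for the three members of the triangle.

\head{Lemma 3.9} {\it The hyperplane $\Gamma'=r_\ell^{-1}I_2(Y)$ of $\Gamma_{00}$ is independent of $\ell$. The isomorphisms $I_2(Y)\cong V^\ell$ can be scaled so that the maps $r_\ell$ define a map $r:\Gamma'\to G$.}

\noindent{\bf Proof.} Let $t$ be the $a$-th triangle through $\ell$, and let $\Gamma(y)\subset\Gamma_{00}$ be the space of sections vanishing on $R(y)$. By Lemma 3.7(1), $f\in\Gamma(y)$ if and only if $r_\ell(f)$ contains the plane $\Pi_y$ of $X_a$ over $y$. Such a quadric contains a conic of $Y$ as well as $C$, so it contains $Y$. Thus $\Gamma(y)$ is the preimage of the line of sections vanishing at $y$ in
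$$I_2(Y)/I_2(X_a)=H^0(\cO_{\PP^1}(1)).$$
For $y\ne y'$ it follows that
$$\Gamma(y)+\Gamma(y')=r_\ell^{-1}I_2(Y),\qquad \Gamma(y)\cap\Gamma(y')=r_\ell^{-1}I_2(X_a).$$
By (3.8) the left sides depend only on $t$. Since the incidence graph is connected, $\Gamma'$ is independent of $\ell$. Also, the three maps $\Gamma'\to V^t$ have the same kernel.

The three distinguished lines $\CC q_{bc}$ in $V^t$ correspond to the three $y$ for which the conic $Y\cap\Pi_y$ is singular. Indeed, the vertex of $q_{bc}$ is a component of such a conic, so $q_{bc}$ contains its plane. Since $C$ is general, these $y$ have reduced fibers. They are characterized by the property that $\Gamma'$ has a base point in $R(y)$, so they depend only on $t$.

Two members $\ell,m$ of $t$ now give two bijections between these three points and the three systems $4A_1$. They differ by a permutation which commutes with the monodromy fixing $\ell$ and $m$. By Theorem 1.5 this group is $WD_4$, which acts on the three systems as $S_3$. So the bijections agree. The two maps $\Gamma'\to V^t$ therefore differ by a scalar $c_{\ell m}$. These scalars have product 1 around each triangle, and we must show that they form a coboundary.

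Since $h^0(L_b\otimes\eta)=0$, the section of $H_a\otimes\eta$ is non-zero at one of the two points $p,p'$ over the $b$-th node, say at $p$. Then $N=L_a(p)$ satisfies the hypothesis of Lemma 3.7(2), and $\omega_C\otimes N^{-1}=L_b(p')$. By (3.8), the non-zero tuple $(r_m(f_N))$ vanishes at $m_a^\pm$ and $m_b^\pm$. By (3.3), some $x_\sigma$ is non-zero. Along each edge of the quadrangle
$$\sigma,\quad\sigma^c,\quad(\sigma^c)^d,\quad\sigma^d,$$
the number $x_\sigma$ is multiplied by the corresponding scalar. So the scalars have product 1 around this quadrangle. The monodromy group is transitive on quadrangles, so the same holds for all of them.

Now rescale so that the scalars are 1 on the ten edges from $\ell$, and on one edge from each $\sigma$ to a neighbor of $\ell$. The quadrangles give the value 1 on all edges from $\sigma$ to neighbors of $\ell$. The triangles give it on the remaining edges.
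\QED

\subsection{Proofs}

\noindent{\bf Proposition 3.10} {\it The map $r$ is an isomorphism of $\Gamma'$ onto $G_0$.}

\noindent{\bf Proof.} We have $\dim\Gamma'=15\le\dim G_0$, so it suffices to show that the image of $r$ contains every $v_\alpha$. Each root belongs to a set of three orthogonal roots, and all orthogonal pairs are conjugate under $WE_6$. So it suffices to obtain $v_{e_a+e_b}+v_{e_a-e_b}$ for all $\ell,a,b$.

Fix $\ell$ and $a$, and write $H=H_a$. The loci $D_{L_a(p)}$ form a divisor in $C\times A$. For general $x\in A$, its restriction to $C$ is the degeneracy divisor of the two sections of $H\otimes\pi_*x^{-1}$. So it is the divisor of a section of $(H^2\otimes\eta)\boxtimes\cO(2\Theta)$. This section gives a linear map
$$\Psi:H^0(H^2\otimes\eta)^*\to H^0(A,2\Theta)$$
which takes evaluation at $p$ to an equation of $D_{L_a(p)}$. By Lemma 3.7(2), its image lies in $\Gamma'$. Moreover
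$$r_\ell\Psi:H^0(H^2\otimes\eta)^*\to I_2(X_a)=H^0(H)^*$$
takes evaluation at a general $p$ to a non-zero multiple of evaluation at $p$. Since $H$ has no base points, the transpose of $r_\ell\Psi$ is multiplication by a non-zero section $s$ of $H\otimes\eta$.

Let $\bar C$ be the nodal sextic. By adjunction, the sections of $H^3$ are the differentials on $C$ with at most simple poles over the nodes. For $u\in H^0(H^2\otimes\eta)$, let $\xi_b(u)$ be the sum of the residues of $us$ at the two points over the $b$-th node. The residue theorem gives
$$\sum_b\xi_b=0 .$$
The functional $\xi_b$ is a combination of the evaluations at those two points. So $r\Psi(\xi_b)$ vanishes at $m_a^\pm$ and $m_b^\pm$, by (3.8). By Lemma 3.4(1) and (2), there is a constant $c$ such that
$$r\Psi(\xi_b)=c\,(v_{e_a+e_b}+v_{e_a-e_b})\qquad\mbox{for all }b .$$

Suppose that $c=0$. Then $\xi_b(sl)=0$ for all $b$ and all linear forms $l$. So $s^2l$ is a section of $\omega_{\bar C}=\cO_{\bar C}(3)$ for every $l$, and $s^2$ is the equation of a conic $Q$. This conic is reduced, since $\eta\ne0$. It misses the nodes, since $h^0(L_b\otimes\eta)=0$. The equation of $\bar C$ restricts to a square on each component of $Q$.

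Fix the four nodes. For a given $Q$, such restrictions depend on at most 7 parameters. The kernel of restriction is the 3-dimensional space of quartics singular at the nodes. So these sextics depend on at most $5+7+3-1=14$ parameters. As $C$ is general, this is a contradiction.
\QED

\noindent{\bf (3.11) Proof of Theorem 3.1 and Corollary 3.2.} Under $r$, the subspace $\Gamma_\ell\subset\Gamma'$ becomes the kernel of $G_0\to V^\ell$. So Proposition 3.5 gives the embedding. Any embedding with the stated property lands in $\PP\Gamma'$, since the lines of $S$ span $\PP^3$. It is therefore unique, by the same proposition.

Let $\widetilde\A$ be the Galois closure of $\R_6$ over $\A_5$. By the normal basis theorem, there is a $WE_6$-equivariant rational map from $\widetilde\A$ to the complement of the reflection hyperplanes in ${\rm Hom}(\Lambda,\CC)$. Blowing up six points of a cuspidal cubic, as in Proposition 3.5, turns it into an equivariant family of marked smooth cubic surfaces. (This step works for any $WE_6$-extension, cf.\ [Sh].) By uniqueness, the image of the surface in $\PP\Gamma_{00}$ is Galois invariant, so it descends.
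\QED

\section{Global families}

At the general point of any divisor other than $N_0'$, the Prym fiber consists of 27 distinct points. We show that no family of cubic surfaces, in $|2\Theta|$ or elsewhere, is smooth at all of these points.

\head{Theorem 4.1} {\it Let $U\subset\A_5$ be a non-empty Zariski open set carrying a family of smooth cubic surfaces whose scheme of lines is birational, over $U$, to $\R_6$. Then the complement of $U$ contains a prime divisor other than $N_0'$.}

\noindent{\bf Proof.} Suppose not. Let $Y$ be the smooth quintic del Pezzo surface, and let $\cH\subset|-2K_Y|=\PP^{15}$ be the set of smooth curves. Its complement is an irreducible hypersurface, so every unit on $\cH$ is constant. Birationally, $\cH$ is the $S_5$-cover of $\M_6$ which numbers the five $g^1_4$'s. Let $\cH'\to\cH$ be the finite \'etale cover parametrizing pairs $(C,\eta)$.

In our family, incidence must agree with the tetragonal relation, since this is the only $WE_6$-invariant relation of valency 10. So the five tritangent planes through a line define an $S_5$-equivariant rational map
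$$z:\cH'\dashrightarrow\M_{0,5}.$$
It is regular wherever the Prym lies in $U$. By (1.3), the only divisor on which this can fail is the preimage $\cQ'$ of $\cQ$. This divisor is irreducible: by Theorem 1.5, the monodromy over $\cQ$ permutes the five $g^1_4$'s as $S_5$.

Consider the unit
$$u=\frac{(z_1-z_2)^3\,(z_3-z_4)(z_3-z_5)(z_4-z_5)}{\prod_{c=3}^5(z_1-z_c)(z_2-z_c)}$$
on $\M_{0,5}$. The product of its $S_5$-conjugates is constant, and their pullbacks all have the same order along $\cQ'$. This order is therefore zero. So $z^*u$ is a unit on $\cH'$, and its norm to $\cH$ is a non-zero constant.

Let $D_{ab}\subset\bar\M_{0,5}$ be the boundary divisors. The function $u$ vanishes on $D_{12},D_{34},D_{35},D_{45}$ and has poles on the other six. The transposition $(12)$ has no fixed point in $\M_{0,5}$. It has none on the polar divisors either, since it exchanges the disjoint curves $D_{1c}$ and $D_{2c}$. So $u$ is regular and zero at every fixed point of $(12)$.

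Along $\cU$, the local monodromy is a reflection fixing the given line, and it transposes two of the five $g^1_4$'s. Hence there is a valuation $\nu$ of $\CC(\cH)$, over the Gieseker--Petri divisor, whose inertia group is generated by $(12)$. Since $\R_6\to\M_6$ is \'etale, each extension $\nu'$ of $\nu$ to $\CC(\cH')$ has the same inertia group in $S_5$. The center of $\nu'$ on $\bar\M_{0,5}$ is thus fixed pointwise by $(12)$, so $\nu'(z^*u)>0$. The norm of $z^*u$ then has positive order at $\nu$, and cannot be a non-zero constant.
\QED

\end{document}
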